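\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\cO{{\mathcal O}}
\newcommand\g{{\mathfrak g}}
\newcommand\oX{\overline{X}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\ord{\operatorname{ord}}
\newcommand\dv{\operatorname{div}}

\title[Cotangent bundles of spherical varieties]{Affine closures of
cotangent bundles of spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

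\begin{document}

\begin{abstract}
Let $G$ be a connected reductive complex algebraic group and let $X$
be a smooth spherical $G$-variety. The \emph{affine closure} of the
cotangent bundle $T^*X$ is the spectrum of its algebra of regular
functions. We prove that (1) this algebra is finitely generated, and
(2) the affine closure has symplectic singularities. For the basic
affine space of $G$, statement (2) is the Ginzburg--Kazhdan
conjecture, proved by Gannon. Our theorem applies to the partial
implosions attached to all parabolic subgroups of all reductive
groups. When $X$ is projective, we also prove that the projectivized
cotangent bundle is of Fano type, and hence a Mori dream space.
\end{abstract}

\maketitle

\section{Introduction}

A normal variety is said to have \emph{symplectic singularities} if
its smooth locus carries a symplectic form that extends to a regular
$2$-form on a resolution. This notion is due to Beauville \cite{Be}.
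Ginzburg and Kazhdan conjectured in \cite{GK} that the affine closure
of $T^*(G/U)$ has symplectic singularities, where $U$ is a maximal
unipotent subgroup of a reductive group $G$. Finite generation of its
coordinate algebra had been obtained by Ginzburg and Riche \cite{GR}.
The conjecture was proved by Jia \cite{Ji} in type $A$, and by Gannon
\cite{Ga} in general.

Fu and Liu considered the same question for other smooth varieties
$X$. They answered it affirmatively for quasi-affine horospherical
homogeneous spaces in \cite{FL2}. In \cite{FL1} they did so for
projective toric varieties, for projective horospherical varieties
with small boundary, and for the quintic del Pezzo threefold. Another
family of examples comes from hyperk\"ahler geometry. If $U_P$ is the
unipotent radical of a parabolic subgroup, the affine closure of
$T^*(G/U_P)$ is called a \emph{partial implosion}; see
\cite{DKS,BDGHZ}. Here finite generation is an instance of Hilbert's
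fourteenth problem. Gannon and Webster \cite{GW} proved it for
$\operatorname{GL}_n$ and $\operatorname{SL}_n$ by realizing these
spaces as Coulomb branches, which have symplectic singularities by
\cite{Bel}.

Toric varieties, horospherical varieties and the spaces $G/U_P$ are
all spherical under suitable reductive groups. In this paper we settle
both questions, finite generation and the nature of the singularities,
for every smooth spherical variety.

Let us fix some notation. Varieties are irreducible and defined over
$\C$. We write $\C[Z]$ for the algebra of regular functions on a
variety $Z$, and $\C(Z)$ for its function field. The \emph{affine
closure} of $Z$ is $\Spec\C[Z]$. The letter $G$ denotes a connected
reductive group, and $\g$ is its Lie algebra. A normal $G$-variety $X$
is \emph{spherical} if a Borel subgroup of $G$ has a dense orbit in
$X$. Its \emph{rank} is the rank of the lattice of weights of that
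Borel subgroup in $\C(X)$. If $X$ is smooth, we denote by $\omega$ the
canonical symplectic form on $T^*X$, and we grade
\[
\C[T^*X]=\bigoplus_{m\geq 0}H^0(X,\Sym^m T_X)
\]
by the degree along the fibers.

Our main result is Theorem \ref{thm:main}. It says that, for a smooth
spherical variety $X$, the algebra $\C[T^*X]$ is finitely generated,
the map from $T^*X$ to its affine closure is birational, and the
affine closure has symplectic singularities. Finite generation still
holds if one adjoins the sections of finitely many line bundles. We do
not require $X$ to be homogeneous, quasi-affine or complete. The
partial implosions are treated in Corollary \ref{coro:implosion}.

The proof rests on a criterion that makes no reference to a group, see
Theorem \ref{thm:criterion}. Consider a smooth variety, projective
over an affine base, with a volume form that has logarithmic poles
along a divisor $D$. If all strata of $D$ dominate the base, then
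multiplication by a function on the base clears denominators without
changing orders along these strata. If moreover the complement of $D$
has affine generic fiber, this produces enough functions with poles
along $D$ to turn a log canonical pair into a klt pair. The results of
\cite{BCHM} then apply. We verify the hypotheses for the logarithmic
cotangent bundle of a toroidal completion of $X$. That bundle and its
proper moment map were studied by Knop \cite{Kn94} and by Bien and
Brion \cite{BB}. The use of the minimal model program in this problem
goes back to Fu and Liu.

Finally, we turn to projective spherical varieties. We show in Theorem
\ref{thm:fano} that the projectivized cotangent bundle is of Fano
type. For toric varieties, finite generation of its Cox ring is due to
Hausen and S\"u\ss\ \cite{HS}, and the Fano type property to
\cite{FL1}.

\section{Preliminaries}

We use the terminology of \cite{KM} for pairs. A \emph{divisorial
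valuation} of a function field is the order of vanishing $v=\ord_E$
along a prime divisor $E$ on some normal model. We identify prime
divisors on different models when they define the same valuation.

\begin{definition}
Let $\Omega$ be a nonzero rational differential form of top degree.
For $v=\ord_E$ we put
\[
a_\Omega(v)=1+\ord_E(\Omega).
\]
This integer does not depend on the model containing $E$.
\end{definition}

\begin{remark}\label{rem:discrepancy}
(1) Let $Z$ be a normal model, $f\in\C(Z)^*$ and $\varepsilon\in\Q$.
Put $\Delta=-\dv_Z(\Omega)+\varepsilon\dv_Z(f)$. Then
$K_Z+\Delta\sim_\Q0$. If $v$ has a center on $Z$, its log discrepancy
with respect to $(Z,\Delta)$ is $a_\Omega(v)-\varepsilon v(f)$.

\noindent (2) Suppose that $Z$ is smooth and that $\dv_Z(\Omega)=-D$,
where $D$ is a reduced divisor with simple normal crossings. A
\emph{stratum} of $D$ is an irreducible component of an intersection
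of components of $D$. If $v$ has a center on $Z$, then
$a_\Omega(v)\geq0$. If equality holds, the center is a stratum. See
\cite[\S 2.1]{Ko}.
\end{remark}

\begin{definition}
Let $Z$ be a normal variety, projective over an affine variety $S$. We
say that $Z$ is \emph{of Fano type over $S$} if there is an effective
$\Q$-divisor $\Delta$, big over $S$, such that $(Z,\Delta)$ is klt and
$K_Z+\Delta\sim_\Q0$. We omit $S$ when it is a point.
\end{definition}

\begin{theorem}[Birkar, Cascini, Hacon and McKernan]\label{thm:bchm}
\

\begin{enumerate}
\item Let $(Z,\Delta)$ be a quasi-projective klt pair, and let
$E_1,\dots,E_k$ be exceptional divisors over $Z$ with log discrepancy
less than $1$. Then there is a projective birational morphism
$Z'\to Z$, with $Z'$ normal and $\Q$-factorial, whose exceptional
divisors are exactly $E_1,\dots,E_k$.

\item Let $Z$ be $\Q$-factorial and of Fano type over an affine
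variety. Then, for any Weil divisors $N_1,\dots,N_l$ on $Z$, the
$\C$-algebra
\[
\bigoplus_{b_1,\dots,b_l\geq0}H^0(Z,b_1N_1+\dots+b_lN_l)
\]
is finitely generated.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), see \cite[Cor.~1.4.3]{BCHM}. Assertion (2) is the usual
consequence of \cite[Cor.~1.1.9]{BCHM}; compare
\cite[Cor.~1.3.2]{BCHM}. Indeed, since $\Delta$ is big, we may assume
that $\Delta=2A+B$ with $A\geq0$ ample and $B\geq0$. For large $m$ the
divisors $A+N_i/m$ are ample. Thus $N_i/m\sim_\Q K_Z+A+B_i$, where
$B_i\geq 0$ and $(Z,A+B_i)$ is klt. The cited corollary shows that a
Veronese subalgebra of finite index is finitely generated. The whole
algebra is its integral closure in a finite field extension.
\end{proof}

\begin{theorem}[Namikawa]\label{thm:namikawa}
Let $Y$ be a variety with canonical singularities whose smooth locus
carries a symplectic form. Then $Y$ has symplectic singularities.
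\end{theorem}

\begin{proof}
The singularities of $Y$ are rational by \cite[Thm.~5.22]{KM}, and
they are Gorenstein because $K_Y\sim0$. Now see \cite[Thm.~6]{Na}.
\end{proof}

We will also use two results on spherical varieties.

\begin{theorem}\label{thm:toroidal}
Let $X$ be a spherical $G$-variety of rank $r$, with open orbit $X_0$.
There is a smooth projective $G$-variety $\oX$, containing $X_0$ as an
open orbit, with the following properties.
\begin{enumerate}
\item The boundary $\partial=\oX\setminus X_0$ is a divisor with
simple normal crossings. Its strata are the closures of the non-open
orbits.
\item The action map $\g\otimes\cO_{\oX}\to T_{\oX}(-\log\partial)$ is
surjective.
\item Every closed orbit in $\oX$ has codimension $r$.
\item The inclusion $X_0\subset\oX$ extends to an open immersion
$X'\subset\oX$, where $X'\subset X$ is a $G$-stable open subset whose
complement has codimension at least $2$.
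\end{enumerate}
\end{theorem}

\begin{proof}
Take a smooth projective toroidal embedding of $X_0$ that dominates an
equivariant completion of $X$. For its existence, and for (1)--(3),
see \cite[\S\S 29--30]{Ti} and \cite[\S 2]{BB}. Property (4) holds
because a proper birational morphism onto a normal variety is an
isomorphism over all points of codimension one.
\end{proof}

Recall that an orbit $Gw$ in a symplectic $G$-variety is
\emph{coisotropic} if its tangent space $\g w$ contains its
skew-orthogonal space $(\g w)^\perp$.

\begin{theorem}[Knop]\label{thm:knop}
Let $X_0$ be a spherical homogeneous space of dimension $n$ and rank
$r$. Then the general $G$-orbits in $T^*X_0$ are coisotropic, of
dimension $2n-r$.
\end{theorem}

\begin{proof}
See \cite[Satz~7.1]{Kn90} or \cite[\S 8]{Ti}.
\end{proof}

\begin{remark}\label{rem:moment}
The moment map $\mu:T^*X_0\to\g^*$ satisfies
$\ker d_w\mu=(\g w)^\perp$. Hence the rank of $d_w\mu$ equals
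$\dim\g w$, and the image of $\mu$ has dimension $2n-r$.
\end{remark}

\section{Horizontal pairs and affine closures}

We first establish the general criterion, Theorem
\ref{thm:criterion}. We then check its hypotheses for cotangent
bundles of spherical varieties, and obtain Theorem \ref{thm:main}.

\begin{definition}\label{defi:horizontal}
Let $W$ be a smooth variety and $p:W\to S$ a projective morphism to an
affine variety, with $\C[W]=\C[S]$. Let $\Omega$ be a rational form of
top degree on $W$ such that $D=-\dv_W(\Omega)$ is a reduced effective
divisor with simple normal crossings. We call $(W,D)$ a
\emph{horizontal pair} if
\begin{enumerate}
\item every stratum of $D$ dominates $S$, and
\item the generic fiber of $W\setminus D\to S$ is affine.
\end{enumerate}

A \emph{vertical extension} of $W\setminus D$ is a smooth variety $M$,
together with a morphism $\varphi:M\to W$, such that $\varphi$ is an
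isomorphism over $W\setminus D$, $\dv_M(\Omega)=0$, and
$\varphi^{-1}(D)$ does not dominate $S$.
\end{definition}

In the next three statements, $(W,D)$ is a horizontal pair and $M$ is
a vertical extension. The generic fiber $M_\eta$ of $M\to S$ is also
the generic fiber of $W\setminus D\to S$. In particular, it is affine.

\begin{lemma}\label{lem:denominators}
We have $\C[M]\otimes_{\C[S]}\C(S)=\cO(M_\eta)$, and the quotient
field of $\C[M]$ is $\C(M)$. Moreover, there is a nonzero finite
dimensional subspace $V\subset\C[M]$ that generates $\cO(M_\eta)$ as a
$\C(S)$-algebra and whose elements vanish on $\varphi^{-1}(D)$.
\end{lemma}

\begin{proof}
The first equality is flat base change. The assertion about the
quotient field follows, since $M_\eta$ is affine. By clearing
denominators, we find finitely many nonzero generators of the
$\C(S)$-algebra $\cO(M_\eta)$ that lie in $\C[M]$. The ideal of
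$\varphi^{-1}(D)$ in $\C[M]$ contains a nonzero element $s\in\C[S]$.
Multiply the generators by $s$, and let $V$ be their linear span.
\end{proof}

\begin{proposition}\label{prop:klt}
Let $V$ be any subspace as in Lemma \ref{lem:denominators}, and let
$f\in V$ be general. Then, for all sufficiently small rational
$\varepsilon>0$, the divisor $\Delta=D+\varepsilon\dv_W(f)$ satisfies
$\Delta\geq\frac12D$, and $(W,\Delta)$ is klt. In other words,
\begin{equation}\label{eqn:klt}
a_\Omega(v)>\varepsilon\,v(f)
\end{equation}
for every divisorial valuation $v$ with a center on $W$.
\end{proposition}

\begin{proof}
All poles of $f$ on $W$ lie in $D$. Hence $\Delta\geq\frac12D$ for
small $\varepsilon$.

Choose a projective birational morphism $\widetilde W\to W$, with
$\widetilde W$ smooth, such that the fractional ideal generated by $V$
is invertible, say $V\cdot\cO_{\widetilde W}=\cO_{\widetilde W}(-F)$.
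We may assume that $F$ and $\dv_{\widetilde W}(\Omega)$ are supported
on a divisor $\sum F_j$ with simple normal crossings. Put
$v_j=\ord_{F_j}$. The coefficient of $F_j$ in $F$ is
\[
m_j=\min\bigl\{v_j(h)\mathrel{:}h\in V\setminus\{0\}\bigr\}.
\]
For general $f\in V$ we have $\dv_{\widetilde W}(f)=F+H$, where $H$ is
a general member of a base point free linear system. By Bertini's
theorem, $H+\sum F_j$ is reduced and has simple normal crossings. The
crepant pull-back of $\Delta$ to $\widetilde W$ is
\[
\varepsilon H+\sum_j\bigl(1-a_\Omega(v_j)+\varepsilon m_j\bigr)F_j .
\]
By \cite[Cor.~2.31]{KM}, it is enough to show that all these
coefficients are less than $1$ when $\varepsilon$ is small. This is
clear for $H$, and for those $F_j$ with $a_\Omega(v_j)>0$.

For the remaining $F_j$, Remark \ref{rem:discrepancy} shows that
$a_\Omega(v_j)=0$ and that the center of $v_j$ on $W$ is a stratum of
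$D$. This stratum dominates $S$, so $v_j$ is trivial on $\C(S)$.
Suppose that $m_j\geq0$. Then $v_j$ is nonnegative on the
$\C(S)$-algebra generated by $V$, which is $\cO(M_\eta)$. Since
$M_\eta$ is affine, $v_j$ has a center on $M_\eta$, and hence on
$W\setminus D$. This contradicts the uniqueness of its center on $W$.
Thus $m_j<0$, and the coefficient of $F_j$ is less than $1$.
\end{proof}

\begin{theorem}\label{thm:criterion}
Let $(W,D)$ be a horizontal pair and $M$ a vertical extension of
$W\setminus D$. Then, for any divisors $L_1,\dots,L_l$ on $M$, the
algebra
\begin{equation}\label{eqn:algebra}
\bigoplus_{a\in\Z^l}H^0(M,a_1L_1+\dots+a_lL_l)
\end{equation}
is finitely generated. In particular, $Y=\Spec\C[M]$ is a normal
variety, birational to $M$.

Moreover, every prime divisor of $Y$ is a prime divisor of $M$, and
$Y$ has canonical singularities.
\end{theorem}

\begin{proof}
Fix $V$, $f$, $\varepsilon$ and $\Delta$ as in Proposition
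\ref{prop:klt}. Let $E_1,\dots,E_k$ be the components of the divisor
$\varphi^{-1}(D)$. We have $a_\Omega(\ord_{E_i})=1$, whereas
$a_\Omega$ vanishes on the components of $D$. Hence the $E_i$ are
exceptional over $W$. Since $f$ vanishes on $E_i$, the log discrepancy
of $E_i$ with respect to $(W,\Delta)$ is
$1-\varepsilon\ord_{E_i}(f)<1$. By Theorem \ref{thm:bchm}, there is a
projective birational morphism $W'\to W$, with $W'$ normal and
$\Q$-factorial, that extracts exactly the $E_i$. Let $D'$ be the
strict transform of $D$. The prime divisors of $W'$ are then those of
$M$, together with the components of $D'$.

Put $\Delta'=-\dv_{W'}(\Omega)+\varepsilon\dv_{W'}(f)$. Then
$\Delta'\geq\frac12D'$ and $K_{W'}+\Delta'\sim_\Q0$. The pair
$(W',\Delta')$ is klt by \eqref{eqn:klt}. For large $b$, the space
$H^0(W',bD')$ contains $1$ and $V$, and these generate $\C(W')$ over
$\C(S)$. Hence $D'$ is big over $S$, and so is $\Delta'$. We conclude
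that $W'$ is of Fano type over $S$.

Regard the $L_j$ as Weil divisors on $W'$. Our description of the
prime divisors of $W'$ gives
\[
H^0\Bigl(M,\sum a_jL_j\Bigr)=
\bigcup_{b\geq0}H^0\Bigl(W',\sum a_jL_j+bD'\Bigr)
\]
as subspaces of $\C(M)$. Thus the algebra \eqref{eqn:algebra} is a
homomorphic image of the algebra that Theorem \ref{thm:bchm}(2)
attaches to the divisors $L_1,-L_1,\dots,L_l,-L_l,D'$. It is therefore
finitely generated. The case $l=0$, together with Lemma
\ref{lem:denominators}, shows that $Y$ is a normal variety birational
to $M$.

The Krull domain $\C[M]$ is the intersection, in its quotient field,
of the valuation rings of the prime divisors of $M$. Every such
defining family contains the localizations at all primes of height
one, see \cite[Thm.~12.3]{Ma}. So every prime divisor of $Y$ is a
prime divisor of $M$. In particular $\dv_Y(\Omega)=0$, and $K_Y$ is
Cartier.

Finally, let $v$ be a divisorial valuation with a center on $Y$. Then
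$v$ is nonnegative on $\C[M]$, and in particular on $\C[S]$. As $W$ is
proper over $S$, the valuation $v$ has a center on $W$. Since
$f\in\C[M]$, inequality \eqref{eqn:klt} gives
$a_\Omega(v)>\varepsilon v(f)\geq0$. But $a_\Omega(v)$ is an integer,
and it is the log discrepancy of $v$ over $Y$. Hence $Y$ has canonical
singularities.
\end{proof}

Neither of the two conditions in Definition \ref{defi:horizontal} can
be omitted, even when $M=W\setminus D$.

\begin{example}\label{exam:conditions}
(1) Let $W$ be the total space of a line bundle of negative degree on
an elliptic curve, and let $D$ be the zero section. Then $S$ is the
cone obtained by contracting $D$, and only the first condition fails.
The affine closure of $W\setminus D$ is $S$, whose vertex is not a
rational singularity.

\medskip

\noindent (2) Let $W$ be the blow-up of $\PP^2$ at nine very general
points of a smooth cubic, and let $D$ be the strict transform of the
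cubic. Then $S$ is a point, and only the second condition fails. The
normal bundle of $D$ has degree $0$ and infinite order, so
$\C[W\setminus D]=\C$. If $L$ is ample, then $h^0(W,L+bD)$ is
unbounded by the Riemann--Roch theorem. Thus the graded piece
$H^0(W\setminus D,L)$ is not a finite module over the piece of degree
zero, and the algebra \eqref{eqn:algebra} is not finitely generated.
\end{example}

We now return to cotangent bundles. Let $X$ be a smooth spherical
$G$-variety of dimension $n$ and rank $r$, and let $X_0$, $X'$, $\oX$
and $\partial$ be as in Theorem \ref{thm:toroidal}. From here on,
$\pi:W\to\oX$ is the total space of $\Omega^1_{\oX}(\log\partial)$,
and $D=\pi^{-1}(\partial)$. Thus $W\setminus D=T^*X_0$.

By Theorem \ref{thm:toroidal}(2), $W$ is a subbundle of
$\oX\times\g^*$. The second projection is a projective morphism
$\mu:W\to\g^*$ that extends the moment map. Its Stein factorization is
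\[
W\overset{p}{\longrightarrow}S=\Spec\C[W]\longrightarrow\g^*.
\]
By Remark \ref{rem:moment} we have $\dim S=2n-r$.

Put $\Omega=\omega^n$. In local coordinates for which
$\partial=\{x_1\cdots x_k=0\}$, the tautological form on $W$ is
$\sum_{i\leq k}y_i\,dx_i/x_i+\sum_{i>k}y_i\,dx_i$. Hence $\Omega$ is a
nonzero constant multiple of
\[
\frac{dx_1\wedge dy_1\wedge\dots\wedge dx_n\wedge dy_n}{x_1\cdots x_k},
\]
and $\dv_W(\Omega)=-D$.

The next two lemmas are consequences of Knop's study of the moment map
in \cite{Kn90,Kn94}. We derive them from Theorems \ref{thm:toroidal}
and \ref{thm:knop}, in the form that we need.

\begin{lemma}\label{lem:strata}
Every stratum of $D$ dominates $S$.
\end{lemma}

\begin{proof}
Each stratum contains $W_Z=\pi^{-1}(Z)$ for some closed orbit
$Z\subset\oX$. Since $\dim W_Z=2n-r=\dim S$, it suffices to find a
point of $W_Z$ that is isolated in its fiber under $\mu|_{W_Z}$.

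The orbit $Z$ lies on exactly $r$ components of $\partial$ and meets
no other. Taking residues along them gives an exact sequence
\[
0\longrightarrow\Omega^1_Z\longrightarrow
\Omega^1_{\oX}(\log\partial)|_Z\longrightarrow\cO_Z^{\,r}
\longrightarrow0 .
\]
So there is a morphism $\rho:W_Z\to\C^r$ with $\rho^{-1}(0)=T^*Z$. The
fibers of $\mu|_{W_Z}$ are complete, and hence $\rho$ is constant on
their connected components. It follows that any such component that
meets $T^*Z$ is contained in $T^*Z$.

The restriction of $\mu$ to $T^*Z$ is the moment map of the flag
variety $Z$. It is generically finite, by Richardson's dense orbit
theorem \cite{Ri}. Thus a general point of $T^*Z$ has the required
property.
\end{proof}

\begin{lemma}\label{lem:fibers}
The generic fiber of $T^*X_0\to S$ is affine.
\end{lemma}

\begin{proof}
Let $U\subset T^*X_0$ be the open subset where the orbits have the
maximal dimension $2n-r$. By Theorem \ref{thm:knop} and continuity,
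all orbits in $U$ are coisotropic. Let $\xi$ be a general point of
$\mu(T^*X_0)$, and put $F=\mu^{-1}(\xi)\cap T^*X_0$. Generic
smoothness and Remark \ref{rem:moment} show that $F$ is smooth of pure
dimension $r$, and that $F\subset U$. For every $w\in F$ we therefore
have
\[
T_wF=(\g w)^\perp=\g w\cap\ker d_w\mu=\g_\xi w,
\]
where the last equality comes from the equivariance of $\mu$. Hence
all orbits of $G_\xi^0$ in $F$ are open, and they are the connected
components of $F$.

By Rosenlicht's theorem, there are $G$-invariant rational functions
$h_1,\dots,h_r$ that are regular, with independent differentials, on a
dense open subset $U'\subset U$. Since $\xi$ is general, each
component of $F$ contains a point $w\in U'$. On $U'$, the Hamiltonian
vector fields of the $h_i$ span the spaces skew-orthogonal to the
orbits. Their local holomorphic flows thus carry $w$ to any nearby
point of $F$. These flows commute with the vector fields coming from
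$\g$, so they preserve isotropy Lie algebras. It follows that
$G_\xi^0$ normalizes $\g_w$, and hence also the subgroup
$G_w^0\subset G_\xi^0$. The component $G_\xi^0w$ is then the quotient
of the affine algebraic group $G_\xi^0/G_w^0$ by a finite subgroup. So
$F$ is affine.

A general fiber of $T^*X_0\to S$ is closed in some such $F$, and is
therefore affine. To pass to the generic fiber, choose a model of this
morphism over a countable algebraically closed subfield of $\C$. A
very general closed fiber and the generic fiber are both obtained from
the generic fiber of the model by extension of scalars. Affineness is
preserved and reflected by such extensions.
\end{proof}

Thus $(W,D)$ is a horizontal pair. The inclusion
$\Omega^1_{\oX}\subset\Omega^1_{\oX}(\log\partial)$ induces a morphism
$\varphi:T^*X'\to W$.

\begin{lemma}\label{lem:vertical}
The variety $M=T^*X'$ is a vertical extension of $W\setminus D$.
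\end{lemma}

\begin{proof}
Clearly $\varphi$ is an isomorphism over $T^*X_0$, and $\Omega$ has
neither zeros nor poles on $M$. Let $\partial_i$ be a component of
$\partial$, and put $D_i=\pi^{-1}(\partial_i)$. The residue along
$\partial_i$ is a nonzero function $\rho_i\in\C[D_i]$. It vanishes on
$\varphi(M)\cap D_i$, because a regular $1$-form has no residue.

The morphism $D_i\to S$ is proper, and it is dominant by Lemma
\ref{lem:strata}. So $\C[S]\subset\C[D_i]$ is a finite extension of
domains. Consider an integral equation of least degree for $\rho_i$
over $\C[S]$. Its constant term is a nonzero element of
$\C[S]\cap\rho_i\C[D_i]$. This function vanishes on
$\varphi^{-1}(D_i)$, which therefore does not dominate $S$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth spherical $G$-variety.
\begin{enumerate}
\item For any line bundles $L_1,\dots,L_l$ on $X$, the algebra
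\[
\bigoplus_{m\geq0}\ \bigoplus_{a\in\Z^l}
H^0\bigl(X,\Sym^mT_X\otimes L_1^{a_1}\otimes\dots\otimes L_l^{a_l}\bigr)
\]
is finitely generated. In particular, so is $\C[T^*X]$.

\item The morphism $T^*X\to Y=\Spec\C[T^*X]$ is birational. The form
$\omega$ extends to a symplectic form on the smooth locus of $Y$, and
$Y$ has symplectic singularities.
\end{enumerate}
\end{theorem}

\begin{proof}
The complement of $M=T^*X'$ in $T^*X$ has codimension at least $2$, so
line bundles have the same sections on these two varieties. By Lemmas
\ref{lem:strata}, \ref{lem:fibers} and \ref{lem:vertical}, we may
apply Theorem \ref{thm:criterion} to $M$ and to the pull-backs of the
$L_j$. This proves (1). It also shows that $Y$ is birational to $T^*X$
and has canonical singularities.

Every prime divisor of $Y$ is a prime divisor of $M$. Hence $\omega$
is regular and nondegenerate at all codimension one points of $Y$. On
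a smooth variety, the poles of $\omega$ and the zeros of $\omega^n$
occur along divisors. So $\omega$ is a symplectic form on the whole
smooth locus of $Y$, and Theorem \ref{thm:namikawa} completes the
proof.
\end{proof}

\begin{remark}
If $X$ is quasi-affine, then so is $T^*X$. In this case $T^*X$ is an
open subset of $Y$, and its complement has codimension at least $2$.
\end{remark}

Both parts of Theorem \ref{thm:main} can fail for quasi-affine
$G$-varieties that are not spherical.

\begin{example}
(1) By Nagata's counterexample, there is a unipotent subgroup $H$ of
$G=\operatorname{SL}_N$ such that $\C[x_1,\dots,x_N]^H$ is not
finitely generated. Then $X=G/H$ is quasi-affine, and $\C[X]$ is not
finitely generated; see \cite{Gro}. Since $\C[X]$ is a quotient of
$\C[T^*X]$, the latter is not finitely generated either.

\medskip

\noindent (2) Let $X=W\setminus D$ be the punctured cone of Example
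\ref{exam:conditions}(1). The group $G=\C^*$ acts on $X$ with orbits
of codimension one. The algebra $\C[X]$ consists of the invariants of
$\C[T^*X]$ under the scaling of the cotangent fibers. If the affine
closure of $T^*X$ were a variety with symplectic singularities, then
the cone $\Spec\C[X]$ would have rational singularities by Boutot's
theorem \cite{Bo}. We have seen that it does not.
\end{example}

We end this section with two applications to invariants of
non-reductive groups.

\begin{corollary}\label{coro:implosion}
Let $P\subset G$ be any parabolic subgroup, with Lie algebra
$\mathfrak p$ and unipotent radical $U_P$. Then
\[
\C\bigl[T^*(G/U_P)\bigr]\cong\C[G\times\mathfrak p]^{U_P}
\]
is finitely generated, and its spectrum has symplectic singularities.
\end{corollary}

\begin{proof}
Let $L$ be a Levi subgroup of $P$. The group $G\times L$ acts on
$G/U_P$ by $(g,l)\cdot xU_P=gxl^{-1}U_P$. Choose opposite Borel
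subgroups $B_L$ and $B_L^-$ of $L$, and let $U_P^-$ be the unipotent
radical of the parabolic subgroup opposite to $P$ with respect to $L$.
Then $(U_P^-B_L^-)\times B_L$ is a Borel subgroup of $G\times L$. Its
orbit through the base point is open, since $U_P^-B_L^-B_LU_P$ is open
in $G$. So $G/U_P$ is spherical under $G\times L$, and Theorem
\ref{thm:main} applies.
\end{proof}

\begin{corollary}
Let $H\subset G$ be a closed subgroup such that $G/H$ is spherical,
and let $\mathfrak h^\perp\subset\g^*$ be the annihilator of its Lie
algebra. Then $\C[Z\times\mathfrak h^\perp]^H$ is finitely generated
for every affine $G$-variety $Z$.
\end{corollary}

\begin{proof}
Since $T^*(G/H)=G\times^H\mathfrak h^\perp$, this algebra is
isomorphic to $\bigl(\C[Z]\otimes\C[T^*(G/H)]\bigr)^G$. Now use
Theorem \ref{thm:main} and the reductivity of $G$.
\end{proof}

\section{The projective case}

In this section $X$ is a smooth projective spherical variety of
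dimension $n\geq1$. Let $\PP_X$ be the bundle of lines in $T^*X$, and
let $\zeta$ be the class of $\cO_{\PP_X}(1)$. Then
\[
H^0(\PP_X,m\zeta)=H^0(X,\Sym^mT_X)\quad\text{for }m\geq0,
\qquad K_{\PP_X}\sim-n\zeta .
\]
We use a homogeneous form of Proposition \ref{prop:klt} to construct a
klt boundary on $\PP_X$. The notation $W$, $D$, $S$ and $M=T^*X'$ is
that of Lemma \ref{lem:vertical}.

\begin{lemma}\label{lem:homogeneous}
The space $V$ of Lemma \ref{lem:denominators} can be chosen to consist
of homogeneous functions of a single degree $d\geq1$.
\end{lemma}

\begin{proof}
The algebras $\C[S]\subset\C[M]$ are graded, and the ideal of
$\varphi^{-1}(D)$ is homogeneous. So the generators and the function
$s$ in the proof of that lemma may be taken homogeneous. Some linear
form on $\g^*$ pulls back to a nonzero element of $\C[S]$ of degree
one. Multiplying the generators by suitable powers of this element
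makes their degrees equal and positive.
\end{proof}

\begin{theorem}\label{thm:fano}
Let $X$ be a smooth projective spherical variety of positive
dimension. Then $\PP_X$ is of Fano type. In particular, it is a Mori
dream space, and its nef and pseudoeffective cones are rational
polyhedral.
\end{theorem}

\begin{proof}
Take $V$ as in Lemma \ref{lem:homogeneous}. Choose $f\in V$ and
$\varepsilon<n/d$ as in Proposition \ref{prop:klt}. Let $\PP_W$ be the
bundle of lines in $W$, and let $D_\PP$ be the inverse image of
$\partial$ in $\PP_W$. The projective varieties $\PP_W$ and $\PP_X$
coincide over $X_0$. On each of them, a homogeneous rational function
of degree $m$ on $T^*X_0$ defines a rational section of $\cO(m)$.

The complement of the zero section in $W$ is a $\C^*$-bundle over
$\PP_W$. Hence Proposition \ref{prop:klt} shows that the pair
$\bigl(\PP_W,D_\PP+\varepsilon\dv(f)\bigr)$ is klt. Let $g$ be the
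pull-back by $\mu$ of a general form of degree $n$ on $\g^*$, and put
$\delta=1-\varepsilon d/n$, so that $0<\delta<1$. Since $W$ is a
subbundle of $\oX\times\g^*$, these forms have no common zero on
$\PP_W$. By Bertini's theorem, $(\PP_W,B_W)$ is klt, where
\[
B_W=D_\PP+\varepsilon\dv(f)+\delta\dv(g).
\]

The form $\Omega$ has weight $n$ under the scaling of the fibers. Its
contraction with the Euler vector field defines a rational section
$\Theta$ of the canonical bundle twisted by $\cO(n)$. The divisor of
$\Theta$ is $-D_\PP$ on $\PP_W$, and it is $0$ on $\PP_X$. Choose
$m>0$ such that $m\varepsilon$ and $m\delta$ are integers. As
$\varepsilon d+\delta n=n$, the expression
\[
\sigma=\Theta^{\otimes m}f^{-m\varepsilon}g^{-m\delta}
\]
is a rational $m$-canonical form. On $\PP_W$ the divisor
$-\frac1m\dv(\sigma)$ equals $B_W$. On $\PP_X$ it equals
\[
B_X=\varepsilon\dv(f)+\delta\dv(g),
\]
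which is effective because $f$ and $g$ are regular on $T^*X$. The log
discrepancies of both pairs are computed from $\sigma$, and so they
agree. Thus $(\PP_X,B_X)$ is klt and $K_{\PP_X}+B_X\sim_\Q0$.

By Theorem \ref{thm:main}, the section ring of $\zeta$ has
transcendence degree $2n=\dim\PP_X+1$. Therefore $B_X\sim_\Q n\zeta$
is big, and $\PP_X$ is of Fano type. The last assertions follow from
\cite[Cor.~1.3.2]{BCHM}.
\end{proof}

\end{document}
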